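\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{eucal}

\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{exam}{Example}[section]
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em} \medskip}

\renewcommand{\epsilon}{\varepsilon}
\newcommand\inv{^{-1}}
\newcommand\G{\Gamma}
\newcommand\cG{\mathcal{G}}
\newcommand\bbZ{\mathbb{Z}}
\newcommand\bbF{\mathbb{F}}
\newcommand\Aff{\operatorname{Aff}}
\newcommand\SL{\operatorname{SL}}
\newcommand\gen[1]{\langle #1\rangle}

\begin{document}

\title{The Circle Test of Balance for Finite Gain Groups: \\
    Undecidability with Two Relators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We ask whether a given basis of circles is a reliable test of balance when the gain group is finite.  No algorithm decides this, even for bases of triangles in a graph with three vertices.  The reason is a theorem about groups: no algorithm separates the two-generator, two-relator presentations of the trivial group from those of large groups.  In particular, the existence of a nontrivial finite quotient is undecidable for groups with two relators, the least possible number.  This strengthens both the theorem of Bridson and Wilton on finite quotients and that of Macmanus and Vankov on balanced presentations.
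\end{abstract}


\section{Introduction}\label{intro}

A \emph{gain graph} $(\G,g,G)$ is a graph $\G$ in which each oriented edge $e$ carries an element $g(e)$ of a group $G$, the reversed edge carrying the inverse.  It is \emph{balanced} when the product of the gains around every circle is $1$.  The \emph{Circle Test} of Rybnikov and Zaslavsky (2006) inspects only the circles in one basis of the binary cycle space.  Those authors found the graphs in which every such basis gives the right answer, provided that $\bbZ_3$ is a permitted gain group.  There are four forbidden minors, all small.  One of them is $C_3(3,3,2)$, a triangle with edge multiplicities $3$, $3$, and $2$.

In most graphs, then, some bases are reliable and others are not, and whoever uses the test needs to know which kind is at hand.  For abelian gain groups, the setting of Rybnikov and Zaslavsky (2005), a determinant settles the matter.  In this paper we show that for finite gain groups nothing can take the place of the determinant.  There are three principal results.

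The first is that no algorithm decides whether a given circle basis is reliable for all finite gain groups (Theorem \ref{T:circle}).  The same holds for every class of groups that includes the finite ones.  The problem is undecidable already for bases of triangles in the graphs $C_3(m,m,3)$.  The multiplicity $3$ cannot be lowered, since in $C_3(m,m',2)$ the determinant still suffices (Proposition \ref{P:two}).

The second result, from which the first follows, belongs to group theory.  No algorithm decides whether a group $\gen{u,v \mid R,R'}$ has a nontrivial finite quotient.  Indeed, no algorithm separates the trivial groups of this form from the \emph{large} ones, those in which a subgroup of finite index maps onto a nonabelian free group (Theorems \ref{T:encode} and \ref{T:insep}).  Two relators are the fewest possible, because a one-relator group is cyclic or maps onto $\bbZ$.

The third is a list of consequences (Corollary \ref{C:list}).  Largeness is undecidable for presentations with one more generator than relators, whereas two more generators than relators guarantee it (Baumslag and Pride (1978)).  It is also undecidable whether an acyclic $2$-complex, or a homology $4$-sphere, has a nontrivial finite cover.

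Two earlier theorems come closest to ours.  Bridson and Wilton (2015), building on Slobodskoi (1981), proved that the existence of a nontrivial finite quotient is undecidable for finite presentations in general.  Their presentations have more relators than generators, while those that come from circle bases have equally many of each.  Macmanus and Vankov (2026) solved a problem of Magnus by proving that triviality is undecidable for two generators and two relators.  That covers the Circle Test when \emph{all} gain groups are permitted.  However, the groups in their family never have a nontrivial finite quotient (Example \ref{X:mv}).  Theorem \ref{T:insep} implies both theorems, and its proof assumes neither.

We do borrow several devices from Macmanus and Vankov: a trefoil relation that makes a group collapse when one word vanishes; a double commutator that turns a nontrivial element into a central one; words that survive only one of several substitutions, an idea going back to Neumann and Neumann (1959); and commuting subgroups indexed by the residue classes modulo $q$ in $\bbZ_{q^2}$, for which they credit Ren (2026).  Forcing a word to be central by making it commute with two generating elements is an older idea; see Campbell and Robertson (1980).  What is new here is a way to draw all the needed relations out of two relators without destroying the finite quotients (Lemmas \ref{L:four}--\ref{L:split}), together with the construction of those quotients.


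\section{Definitions}\label{prelim}

Our graphs are finite and connected, and multiple edges are allowed.  We write $C_3(m_1,m_2,m_3)$ for the triangle whose sides have multiplicities $m_1,m_2,m_3$.  A \emph{circle} is the edge set of a simple closed walk; it is \emph{balanced} if that walk has gain $1$.  A \emph{circle basis} is a basis of $Z_1(\G;\bbZ_2)$ that consists of circles.

\medskip
\emph{Definition.}
A circle basis $B$ of $\G$ \emph{implies balance} for a class $\cG$ of groups if every gain graph $(\G,g,G)$ with $G\in\cG$, in which the circles of $B$ are balanced, is itself balanced.
\medskip

Choose a spanning tree $T$.  The \emph{group of the basis}, $\pi(\G,B)$, has a generator for each edge outside $T$ and a relator for each circle of $B$, read around the circle with the edges of $T$ omitted.  It is the fundamental group of $\G$ with a disk attached along each basis circle, so it does not depend on $T$.

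\begin{lem}\label{L:hom}
$B$ implies balance for $\cG$ if and only if every homomorphism from $\pi(\G,B)$ to a member of $\cG$ is trivial.
\end{lem}

\begin{proof}
By switching, which does not affect the balance of any circle, we may take all gains on $T$ to be $1$.  The other gains then define a homomorphism on $\pi(\G,B)$ exactly when the circles of $B$ are balanced.  They all equal $1$ exactly when the gain graph is balanced.
\end{proof}

The abelianization of $\pi(\G,B)$ is the quotient of $Z_1(\G;\bbZ)$ by the oriented circles of $B$.  Its order is the \emph{determinant} of $B$, and $B$ is \emph{integral} if the determinant is $1$; see Kavitha et al.\ (2009).  By Lemma \ref{L:hom}, a basis implies balance for all abelian groups, or for all solvable groups, if and only if it is integral.

In a group we write $a^b=b\inv ab$ and $[a,b]=a\inv b\inv ab$.  A \emph{section} is a quotient of a subgroup.  A word \emph{survives} in a quotient if its image is not $1$.  An algorithm \emph{separates} two disjoint sets of inputs if it halts on every input, accepts all members of the first set, and rejects all members of the second.

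\begin{exam}\label{X:mv}{\rm
The groups used by Macmanus and Vankov (2026), Section 2.2, for the triviality problem satisfy relations
\[
(a^{p+1})^b=a^p, \qquad b=c^3=(Wc)^2
\]
on generators $a,b,c$, where $W$ is a product of commutators of words in $a$ and $b$.  In a finite quotient $a^{p+1}$ and $a^p$ have equal orders, so each generates $\gen a$.  Thus $b$ normalizes $\gen a$, and $W\in\gen a$.  Since $W$ commutes with $b$, we have $W^{p+1}=W^p$.  Hence $W=1$, and then $c=b=a=1$.  Every finite quotient is therefore trivial.
}\end{exam}


\section{Bases on Three Vertices}\label{three}

The group of a basis in a multiple triangle is tame if one side has multiplicity $2$.

\begin{prop}\label{P:two}
The group of any circle basis $B$ of $C_3(m,m',2)$ is cyclic.  Hence $B$ implies balance for all finite groups if and only if it is integral.
\end{prop}

\begin{proof}
Let $f_0,f_1$ form the side of multiplicity $2$, and let $X$ be the set of edges at the opposite vertex.  Each circle other than $f_0f_1$ has exactly two edges in $X$.  Call two edges of $X$ adjacent if they lie in a common basis circle.  A component under this adjacency meets every basis circle evenly, hence every circle evenly.  As any two edges of $X$ lie in a common circle, there is only one component.

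Take for $T$ the edge $f_0$ and one edge of $X$, and orient $X$ away from its common vertex.  In $\pi(\G,B)$, adjacent edges differ by a power of $f_1$.  Thus $f_1$ generates the group.
\end{proof}

One more edge changes the picture.

\begin{prop}\label{P:realize}
From a presentation $\gen{u,v\mid R,R'}$ of a perfect group $\Pi$ one can construct a number $m$ and an integral basis $B$ of $C_3(m,m,3)$, consisting of triangles, whose group is $\Pi$.
\end{prop}

\begin{proof}
Draw two polygons with one common point $0$.  Direct their sides and label them by $u$ and $v$ so that, starting from $0$, they spell $R$ and $R'$.  Say the figure has $m$ points; it then has $m+1$ sides.

The graph has vertices $1,2,3$.  There are three edges $f_0,f_u,f_v$ from $2$ to $3$, and for each point $i$ there are edges $e_i$ from $1$ to $2$ and $e_i'$ from $1$ to $3$.  Put into $B$ the triangle $\{e_i,f_0,e_i'\}$ for each point $i$, and the triangle $\{e_i,f_a,e_j'\}$ for each side from $i$ to $j$ with label $a$.

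With $T=\{e_0,f_0\}$, these triangles give the relations $e_i'=e_i$ and $e_if_a=e_j$.  Eliminating the $e_i$ and $e_i'$ leaves the presentation of $\Pi$ on the generators $f_u,f_v$.  Because $\Pi$ is perfect, our $2m+1$ triangles generate $Z_1(\G;\bbZ)$, which has rank $2m+1$.  They are therefore a basis over $\bbZ$, and so also over $\bbZ_2$.
\end{proof}


\section{Finite Extensions and Trefoil Pairs}\label{tools}

We shall build finite groups a little at a time, by three classical operations.  It is important that each of them keeps a chosen element central.

\begin{lem}\label{L:extend}
Let $\zeta$ be a central element of a finite group $L$.  Each of the following can be achieved in a finite group $L^*\geq L$ in which $\zeta$ is still central.
\begin{enumerate}
\item[(a)] Suppose a subgroup $D\ni\zeta$ of $L$ is identified with a subgroup of a finite group $M$, and $\zeta$ is central in $M$.  Then $M$ embeds in $L^*$ compatibly with the identification.
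\item[(b)] Suppose $\theta$ is an isomorphism between two subgroups of $L$ that contain $\zeta$, and $\theta$ fixes $\zeta$.  Then $\theta$ is conjugation by an element of $L^*$.
\item[(c)] Given $r\geq1$, each $h\in L$ has an $r$th root in $L^*$ whose order is $r$ times that of $h$.
\end{enumerate}
\end{lem}

\begin{proof}
Two free actions of a group on the same finite set are conjugate in the symmetric group.  For (a), let $L$ and $M$ act freely on $|L||M|$ points, conjugate one action so that they agree on $D$, and take the group they generate.  For (b), let $L$ act regularly and adjoin a permutation that induces $\theta$.  For (c), embed $L$ diagonally in the wreath product $L\wr\bbZ_r$.  The root is $(h,1,\ldots,1)$ times a generator of $\bbZ_r$.
\end{proof}

We call $(m,u)$ a \emph{trefoil pair} in a group if $(mu)^3=u^2$.  This is the relation of the trefoil knot group, with $m$ as a meridian.

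\begin{lem}\label{L:trefoil}
Let $(m,u)$ be a trefoil pair.
\begin{enumerate}
\item[(a)] $u^2$ commutes with $m$.
\item[(b)] If $a$ and $a^u$ both commute with $m$, then $a$ commutes with $u$.
\item[(c)] If $m=1$, then $u=1$.
\end{enumerate}
\end{lem}

\begin{proof}
The element $u^2$ commutes with $u$ and with $mu$, which proves (a).  From $mumum=u$ and (a) we obtain
\[
u\inv=m\,(umu\inv)\,m .
\]
This gives (c).  It also gives (b), since there $a$ commutes with $m$ and with $umu\inv$.
\end{proof}

In contrast with (c), a meridian of order $7$ puts no restriction on the order of $u^2$.

\begin{lem}\label{L:adjoin}
Let $D=\gen m\times D_0$ be a finite abelian group in which $m$ has order $7$, and let $b\in D_0$.  There is a finite group $M=\gen{D,u}$ containing $D$ such that $(mu)^3=u^2=b$, the element $u$ centralizes $D_0$, and $[M:D]\geq3$.
\end{lem}

\begin{proof}
Consider the $(2,3,7)$ triangle group $\Delta=\gen{m,u\mid u^2,(mu)^3,m^7}$, and write it as $\mathbf F/\mathbf R$ with $\mathbf F$ free on $m,u$.  It is a perfect Fuchsian group whose quotient surface is a sphere, so $H_2(\Delta;\bbZ)$ has rank $1$.  By Hopf's formula $\mathbf R/[\mathbf R,\mathbf F]$ has rank $3$; it is therefore free abelian on the three relators.  Consequently, if $r$ is the order of $b$, the group
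\[
K=\gen{m,u\mid (mu)^3=u^2,\ m^7=u^{2r}=1}
\]
is a central extension of $\Delta$ by $\gen{u^2}\cong\bbZ_r$.  In it $\gen{m,u^2}\cong\bbZ_7\times\bbZ_r$.

The group $\Delta$ has a subgroup of finite index that is the group of a closed orientable surface.  Over a further subgroup of index $r$ the extension splits, since passing to an $r$-sheeted cover multiplies its class in $H^2(\,\cdot\,;\bbZ_r)=\bbZ_r$ by $r$.  So $K$ has a torsion-free subgroup of finite index, and hence a finite quotient $\bar K$ in which $\gen{m,u^2}$ embeds.

Let $M$ be the central product of $\bar K$ and $D_0$ in which $u^2$ is identified with $b$.  It contains $D$.  The group $M/D_0$ is a quotient of $\Delta$, so it is perfect, and its order is neither $7$ nor $14$.  Thus $[M:D]\geq3$.
\end{proof}


\section{Ternary Presentations}\label{ternary}

Before compressing a presentation to two relators we put it into a standard form.

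\medskip
\emph{Definition.}
A finite presentation of a group $Q$ is \emph{ternary} if $Q$ is perfect, there are at least three generators, and each generator $h$ satisfies $h^3=1$ and has normal closure $Q$.  The group may be trivial.
\medskip

\begin{thm}\label{T:ternary}
From a finite presentation of a group $J$ and a word $w$ one can construct a ternary presentation of a group $Q$, a word $\zeta$ in its generators, and a homomorphism $J\to Q$, such that:
\begin{enumerate}
\item[(a)] $Q$ is the normal closure of the image of $w$.
\item[(b)] If $w$ survives in a finite quotient of $J$, then $Q$ has a finite quotient in which $\zeta$ is central of order $7$.
\end{enumerate}
The numbers of generators and relators of $Q$ do not depend on $w$.
\end{thm}

\begin{proof}
Let $A=\SL_7(\bbF_8)$.  It is perfect, its center has order $7$, and its proper normal subgroups are central.  Hence it is the normal closure of any element of order $3$.  Fix a presentation of $A$ whose generators are all the elements of order $3$.  Let $\alpha,\beta\in A$ be the permutation matrices of two disjoint $3$-cycles.

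Say $J$ has generators $a_1,\ldots,a_r$.  Take the free product of copies $A_1,\ldots,A_{2r+2}$ of $A$, with $\alpha_i,\beta_i\in A_i$ corresponding to $\alpha,\beta$, and put $a_i=\alpha_i\alpha_{r+i}$.  To obtain $Q$, impose the relations of $J$ on the $a_i$, together with
\[
\beta_1=\beta_2=\cdots=\beta_{2r+2}=[[w,\alpha_{2r+1}],\alpha_{2r+2}].
\]
Let $\zeta$ generate the center of $A_1$.  Killing $w$, or any one generator, kills the common element $\beta_i$ and so kills every $A_i$.  Thus the presentation is ternary and (a) holds.

Now let $H$ be a finite quotient of $J$ in which $w\neq1$.  A cyclic group of order $j$ embeds in $(\bbZ[\omega]/j)\rtimes\bbZ_3$, where $\omega$ is a primitive cube root of unity and $\bbZ_3$ acts by multiplication by $\omega$.  All elements outside $\bbZ[\omega]/j$ have order $3$, so each element inside is a product of two elements of order $3$.  By Lemma \ref{L:extend}(a) we may therefore enlarge $H$ so that $a_i=\alpha_i\alpha_{r+i}$ for elements $\alpha_1,\ldots,\alpha_{2r}$ of order $3$.

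The next step is a form of Macmanus and Vankov (2026), Proposition 3.1.  For each $h\in H$ take a nonabelian group $\gen{e_h,f_h}$ of order $27$ and exponent $3$.  Form their central product, in which all $[e_h,f_h]$ become one element $\beta$, and extend it by $H$ acting on the subscripts by right multiplication.  In the resulting finite group $H^*$, the element $\beta$ is central of order $3$.  Put $\alpha_{2r+1}=e_1$ and $\alpha_{2r+2}=f_1$.  Since $w\neq1$,
\[
[[w,e_1],f_1]=[e_w\inv e_1,f_1]=\beta .
\]

Finally, let $\zeta$ generate a new direct factor of order $7$.  Each subgroup $\gen{\alpha_i,\beta,\zeta}$ of $H^*\times\gen\zeta$ is $\bbZ_3\times\bbZ_3\times\bbZ_7$, like its namesake in $A$.  Attach a copy of $A$ along each of them in turn, by Lemma \ref{L:extend}(a).  All the relations of $Q$ hold in the resulting finite group, and $\zeta$ is central.
\end{proof}


\section{Undecidability of the Circle Test}\label{main}

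We can now state the main results.

\begin{thm}[Undecidability of the Circle Test]\label{T:circle}
Let $\cG$ be the class of all finite groups, or any class such that each finite group embeds in one of its members.  No algorithm decides, given $m$ and an integral basis $B$ of triangles in $C_3(m,m,3)$, whether $B$ implies balance for $\cG$.
\end{thm}

\begin{thm}\label{T:encode}
From a finite presentation of a group $J$ and a word $w$ one can construct a presentation $\gen{u,v\mid R,R'}$ of a perfect group $\Pi$ such that:
\begin{enumerate}
\item[(a)] Every nontrivial quotient of $\Pi$ has a section that is a quotient of $J$ in which $w$ survives.
\item[(b)] If $w$ survives in a finite quotient of $J$, then $\Pi$ maps onto a group that has a nonabelian free subgroup of finite index.
\end{enumerate}
The relator $R$ does not depend on $w$.
\end{thm}

In particular, $\Pi$ is trivial if $w=1$ in $J$, and $\Pi$ has a nontrivial finite quotient if and only if $w$ survives in a finite quotient of $J$.

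\begin{thm}\label{T:insep}
Among the two-generator, two-relator presentations of perfect groups, no algorithm separates those of the trivial group from those of large groups.  Moreover, there is a fixed word $R$ such that no algorithm decides, given $R'$, whether $\gen{u,v\mid R,R'}$ has a nontrivial finite quotient.
\end{thm}

Nearly all the work lies in Theorem \ref{T:encode}.  We start from the group $Q$ and the word $\zeta$ of Theorem \ref{T:ternary} and make the presentation of $Q$ symmetric under an affine group.  Next we write down the two relators.  Then we derive enough of their consequences to prove (a), and we solve them in an amalgam of finite groups to prove (b).  The other theorems follow quickly.

\subsection{Selecting Words}\label{select}

Let $Q$ have $l$ generators and let its relators be $U_1,\ldots,U_p$.  Choose a prime
\[
q\equiv5 \pmod 6, \qquad q>\max(l^2+l,\ p+1).
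\]
Let $\Aff$ be the group of invertible affine maps of $\bbF_q$, acting on the right.  For $\gamma\in\Aff$ let $\epsilon(\gamma)=\pm1$ be the quadratic character of its slope.  We index the generators $h_a$ of $Q$ by the set
\[
\Sigma=\{0,1,\ldots,l-2,l\}\subseteq\bbF_q,
\]
and we put $h_a=1$ for $a\notin\Sigma$.

Only the identity of $\Aff$ maps $\Sigma$ into itself.  For if $\gamma$ does so, then $a\gamma-0\gamma\equiv a(1\gamma-0\gamma)$ modulo $q$ for all $a\in\Sigma$, and since $q>l^2+l$ these are equations in integers.  Thus $\gamma$ is the identity or $a\mapsto l-a$, and the latter takes $1$ outside $\Sigma$.

Let $\Phi=\gen{X_a\ (a\in\bbF_q)\mid X_a^3}$.  The group $\Aff$ acts on $\Phi$ by $X_a^\gamma=X_{a\gamma}^{\epsilon(\gamma)}$.  Define $\phi:\Phi\to Q$ by $\phi(X_a)=h_a$.

\begin{lem}\label{L:select}
One can find elements $Y_a\in[\Phi,\Phi]$, for $a\in\bbF_q$, such that $\phi(Y_a)=h_a$ and $\phi(Y_a^\gamma)=1$ for every $\gamma\neq1$.
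\end{lem}

\begin{proof}
For $b\in\Sigma$ let $\Phi_b$ be the normal closure of $X_b$, and let $\Psi$ be the iterated commutator of these $l$ normal subgroups.  Each $\Phi_b$ maps onto $Q$, and $Q$ is perfect, so $\phi(\Psi)=Q$.  Choose $Y_a\in\Psi$ with $\phi(Y_a)=h_a$.  It can be found by enumerating $\Psi$ along with the consequences of the relators of $Q$.

If $\gamma\neq1$, some $b\in\Sigma$ has $b\gamma\notin\Sigma$.  Then $\phi$ kills $X_b^\gamma$, and so it kills $\Phi_b^\gamma$, which contains $Y_a^\gamma$.
\end{proof}

For a word $U$ in the generators of $Q$, write $U(Y)$ for the result of replacing each $h_a$ by $Y_a$.  Define elements of $\Phi$ by
\begin{gather*}
R_j=U_j(Y)\quad(1\leq j\leq p), \qquad
R_{p+1}=X_0\inv\prod_{\gamma\in\Aff}\bigl(Y_{0\gamma}^{\epsilon(\gamma)}\bigr)^{\gamma\inv},\\
\nu=\prod_{\gamma\in\Aff}\zeta(Y)^\gamma ,
\end{gather*}
the products being taken in any fixed order.  Put $R_j=1$ for $j=0$ and for $p+1<j<q$.  If we apply an element of $\Aff$ and then $\phi$ to either product, Lemma \ref{L:select} kills all factors but one.  It follows that
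\begin{equation}\label{E:values}
\phi(R_j^\gamma)=1 \quad\text{and}\quad \phi(\nu^\gamma)=\zeta
\qquad\text{for all $j$ and all $\gamma\in\Aff$.}
\end{equation}

\subsection{The Two Relators}\label{relators}

Let $\mu_0$ be a primitive root modulo $q^4$ with $\mu_0\equiv2\pmod 9$.  Choose $k>0$ with $k(\mu_0-1)\equiv1\pmod{9q^4}$, and set
\[
n=3q^3(q-1), \qquad N=(k+1)^n-k^n .
\]
Modulo $9q^4$ we have $k+1\equiv k\mu_0$ and $\mu_0^n\equiv1$, so $9q^4$ divides $N$.  As $N$ is prime to $k$, there is an integer $\mu$ with $k\mu\equiv k+1\pmod N$.  It satisfies
\[
\mu^n\equiv1\pmod N, \qquad \mu\equiv\mu_0\pmod{9q^4}.
\]

Define words in $u$ and $v$ by
\begin{gather*}
d=u^2,\qquad \lambda=v^2,\qquad y=[d,\lambda],\qquad x=\lambda y^k,\\
t=y^{N/(9q^4)},\qquad z=y^{N/3},\qquad s=y^{N/q^2},\qquad Z_i=z^{xs^i}.
\end{gather*}
Write $R_j$ and $\nu$ as words in the $X_a$ and substitute $Z_{qa}$ for $X_a$, where $0\leq a<q$.  With that understanding put
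\[
P=Z_1^{x\inv},\qquad V=\prod_{j=0}^{q-1}(R_j\nu)^{s^j},\qquad W=[P,t]\,V .
\]
All of these are words in $d$ and $\lambda$.  Finally let $\Omega=([u,x]W)^v$.  Our group is
\begin{equation}\label{E:pi}
\Pi=\gen{\,u,v \mid (u^{2n}v)^3=v^2,\ \ (\Omega u)^3=u^2\,}.
\end{equation}
The first relation depends only on $q$, so it does not depend on $w$.  In an abelian quotient $y=1$, hence $\Omega=1$, and then $u=v=1$.  Thus $\Pi$ is perfect.

The point of using two trefoil pairs is that their two relations are worth four.

\begin{lem}\label{L:four}
The relations of \eqref{E:pi} are equivalent to
\begin{equation}\label{E:four}
(d^nv)^3=v^2,\qquad [u,x]=1,\qquad [W,v]=1,\qquad (Wu)^3=u^2 .
\end{equation}
They imply that $d^n$ and $W$ both commute with $d$ and $\lambda$.
\end{lem}

\begin{proof}
Relations \eqref{E:four} give $\Omega=W$, so they imply \eqref{E:pi}.

Conversely, assume \eqref{E:pi} and put $\Omega_0=[u,x]W$.  By Lemma \ref{L:trefoil}(a), $d^n$ commutes with $\lambda$.  It also commutes with $u$, hence with $\Omega_0$.  Again by Lemma \ref{L:trefoil}(a), $\Omega=\Omega_0^v$ commutes with $d$, hence with $d^n$.  Lemma \ref{L:trefoil}(b), applied to the pair $(d^n,v)$, now shows that $\Omega_0$ commutes with $v$.

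Thus $\Omega=\Omega_0$, and this element commutes with $d$ and $v$.  It therefore commutes with $x$ and $W$, and so with $\Omega W\inv=(x^u)\inv x$, and so with $x^u$.  Lemma \ref{L:trefoil}(b), applied to the pair $(\Omega,u)$, gives $[u,x]=1$.  Then $\Omega=W$, and all the assertions follow.
\end{proof}

\subsection{Collapse}\label{collapse}

In this subsection we compute in an arbitrary quotient $G$ of $\Pi$.

\begin{lem}\label{L:affine}
We have $y^N=1$ and $y^d=y^\mu$.  Hence the subscript of $Z_i$ may be read modulo $q^2$, and
\begin{equation}\label{E:action}
Z_i^3=1,\qquad Z_i^s=Z_{i+1},\qquad Z_i^d=Z_{\mu i}\inv .
\end{equation}
\end{lem}

\begin{proof}
By the definition of $y$ we have $d^\lambda=dy$.  Since $x$ commutes with $d$, it follows that $d=y^{-k}dy^{k+1}$, that is, $(y^k)^d=y^{k+1}$.  So conjugation by $d^n$ takes $y^{k^n}$ to $y^{(k+1)^n}$.  But $d^n$ commutes with $y$.  Therefore $y^N=1$, and then $y^d=y^\mu$.  The rest follows because $z^3=s^{q^2}=1$ and $\mu\equiv-1\pmod3$.
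\end{proof}

By \eqref{E:action}, conjugation by $d^js^{qb}$ acts on the elements $Z_{qa}$ just as the affine map $a\mapsto\mu^ja+b$ acts on the $X_a$, signs included.  Every element of $\Aff$ arises in this way.

The next lemma takes the word $W$ apart.

\begin{lem}\label{L:split}
If $i\not\equiv j\pmod q$, then $Z_i$ and $Z_j$ commute.  Also, $V$ commutes with $s$.
\end{lem}

\begin{proof}
Let $d_0=d^{q(q-1)}$.  The number $\mu^{q(q-1)}$ is congruent to $1$ modulo $q^2$ but not modulo $q^3$.  It is congruent to $4$ modulo $9$, since $q(q-1)\equiv2\pmod6$.  So it equals $1+3q^2r$ with $r$ prime to $3q$.  Recall that $t^{9q^4}=1$.  We conclude that
\[
t^{d_0}=t_0t, \qquad\text{where}\quad \gen{t_0}=\gen{t^{3q^2}}=\gen{z,s},
\]
and that $d_0$ commutes with $t^{3q^2}$.

Thus $d_0$ commutes with $z$, $s$, and $x$, hence with $P$ and $V$.  It also commutes with $W=P\inv P^tV$, by Lemma \ref{L:four}.  So it commutes with $P^t$, and
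\[
P^t=(P^t)^{d_0}=P^{t_0t}.
\]
Therefore $P$ commutes with $t_0$, that is, with both $z$ and $s$.

Conjugating $[P,z]=1$ by $x$ gives $[Z_1,Z_0]=1$.  The powers of $\mu$ run through all units modulo $q^2$, so conjugation by powers of $d$ and $s$ yields the first assertion.  As for the second, $s$ commutes with $P$, $t$, and $W$.
\end{proof}

\begin{prop}\label{P:collapse}
If $G$ is nontrivial, some section of $G$ is a nontrivial quotient of $Q$.
\end{prop}

\begin{proof}
Let $F$ be generated by all the $Z_i$, and $F_j$ by those with $i\equiv j\pmod q$.  By Lemma \ref{L:split} the subgroups $F_0,\ldots,F_{q-1}$ commute with each other.  Hence, if a product with one factor from each $F_j$ equals $1$, every factor lies in the center $Z(F)$.

Apply this to the equation $V^s=V$.  For $1\leq j\leq q-1$ the factors in $F_j$ on the two sides are $(R_{j-1}\nu)^{s^j}$ and $(R_j\nu)^{s^j}$.  Since $s$ normalizes $F$, we get $R_{j-1}\equiv R_j$ modulo $Z(F)$.  But $R_0=1$.  So every $R_j$ lies in $Z(F)$, and $h_a\mapsto Y_a$ defines a homomorphism
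\[
Q\longrightarrow F/Z(F).
\]
We suppose this homomorphism to be trivial and deduce that $G$ is trivial.

Each $Y_a$ now lies in $Z(F)$.  So does each $Y_a^\gamma$, because $\gamma$ is induced by an element that normalizes $F$.  From $R_{p+1}\in Z(F)$ we obtain $Z_0\in Z(F)$, and so $F$ is abelian.  The $Y_a$, being products of commutators, are then equal to $1$, as are the $Y_a^\gamma$.  Hence $V=Z_{p+1}\inv$.  The equation $V^s=V$ now says that all the $Z_i$ are equal.

It follows that $P=z$, which commutes with $t$, and so $W=Z_0\inv$.  But $d$ commutes with $W$ and inverts $Z_0$, and $Z_0^3=1$.  Therefore $W=1$.  By \eqref{E:four} and Lemma \ref{L:trefoil}(c), first $u=1$ and then $v=1$.
\end{proof}

\subsection{Finite Quotients}\label{model}

\begin{prop}\label{P:model}
Suppose $Q$ has a finite quotient $H$ in which $\zeta$ is central of order $7$.  Then $\Pi$ maps onto a group that has a nonabelian free subgroup of finite index.
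\end{prop}

We find values for $d$ and $\lambda$ first, and take their square roots afterwards.

\begin{lem}\label{L:model}
Under the same hypothesis there is a finite group $L$ with elements $d$ and $\lambda$ such that $d^n=1$, the word $x$ commutes with $d$, and the word $W$ is central of order $7$.
\end{lem}

\begin{proof}
Each $h_a$ with $a\in\Sigma$ has order $3$ in $H$, since it normally generates $H$.  By Lemma \ref{L:extend}(c) we may enlarge $H$, keeping $\zeta$ central, so that $h_a=\eta_{qa}^{N/3}$ for an element $\eta_{qa}$ of order $N$.  Put $\eta_i=1$ for all other $i\in\bbZ_{q^2}$.

Let
\[
S=\gen{y,d\mid y^N=d^n=1,\ y^d=y^\mu},
\]
a group of order $Nn$.  Define $t,z,s$ as the same powers of $y$ as before, and let $S_0=\gen{d,s}$.  Each element of $S_0$ is uniquely $d^js^i$ with $j\in\bbZ_n$ and $i\in\bbZ_{q^2}$.  Form the wreath product $H^{S_0}\rtimes S_0$, in which $f^\sigma(\tau)=f(\sigma\tau)$.  The constant function with value $\zeta$ is central, and we call it $\zeta$ too.  Define $y'\in H^{S_0}$ by
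\[
y'(d^js^i)=\eta_i^{\mu^j}.
\]
Then $y'$ has order $N$ and $(y')^d=(y')^\mu$.  No power of $y'$ equals $\zeta$, since $y'(s)=1$.  Thus $\gen{y',d,\zeta}\cong S\times\bbZ_7$.

By Lemma \ref{L:extend}(a), attach $S\times\gen\zeta$ to the wreath product along $S_0\times\gen\zeta$.  By Lemma \ref{L:extend}(b), adjoin an element $x$ with
\[
y^x=y',\qquad d^x=d,\qquad \zeta^x=\zeta .
\]
Call the resulting finite group $L$, and put $\lambda=xy^{-k}$.  Then $[d,\lambda]=(y^k)^dy^{-k}=y$ and $\lambda y^k=x$.  So the words $y$ and $x$ of Section \ref{relators} take the values that bear their names, and \eqref{E:action} holds in $L$.  It remains to evaluate $W$.

Each $Z_i=((y')^{N/3})^{s^i}$ lies in $H^{S_0}$, and $Z_i(1)=\eta_i^{N/3}$.  Thus evaluation at $1$ kills $Z_i$ when $q\nmid i$, and it agrees with $\phi$ on words in the $Z_{qa}$.  Any other coordinate is given by $f(\tau)=f^\tau(1)$.  Let $\tau=d^js^i$.

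If $y'(\tau)\neq1$, then $q$ divides $i$.  If $Z_1(\tau)\neq1$, then $q$ divides $\mu^j+i$.  These cannot both happen, so $Z_1$ commutes with $y'=y^x$.  Hence $P$ commutes with $y$, and $[P,t]=1$.

Next, $V^\tau$ is the product of the elements $(R_b\nu)^{s^b\tau}$ for $0\leq b<q$, and $s^b\tau=d^js^{\mu^jb+i}$.  For exactly one $b$ is $\mu^jb+i$ divisible by $q$.  For that $b$, conjugation by $s^b\tau$ acts as an element of $\Aff$, and by \eqref{E:values} the factor has value $\zeta$ at $1$.  The other factors have value $1$ there.  So $V(\tau)=\zeta$ for every $\tau$, and $W=\zeta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:model}]
Take $L$ from Lemma \ref{L:model} and form $L\times\gen\delta\times\gen{\delta'}$, where $\delta$ has order $7n$ and $\delta'$ has order $|L|$.  Replace $d$ by $d\delta$ and $\lambda$ by $\lambda\delta'$.  This leaves $y$ unchanged and replaces $x$ by $x\delta'$.  It does not change $W=\zeta$, in which $x$ occurs only as a conjugator.  With the new values, $d^n=\delta^n$ is central of order $7$ and lies outside $\gen{\lambda,\zeta}$.  Also $\gen{d,x}$ is abelian and meets $L$ trivially, so it does not contain $\zeta$.

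Apply Lemma \ref{L:adjoin} with $m=d^n$, $D_0=\gen{\lambda,\zeta}$, and $b=\lambda$, and attach the resulting group by Lemma \ref{L:extend}(a).  We obtain, in a larger finite group, an element $v$ with
\[
(d^nv)^3=v^2=\lambda, \qquad [W,v]=1 .
\]
Let $L_1=\gen{d,v}$.  It contains the abelian group $D=\gen\zeta\times\gen{d,x}$, and properly so, because $[d,\lambda]\neq1$.

Apply Lemma \ref{L:adjoin} again, with $m=\zeta$, $D_0=\gen{d,x}$, and $b=d$.  We obtain a finite group $M=\gen{D,u}$ with
\[
(Wu)^3=u^2=d, \qquad [u,x]=1 .
\]
All of \eqref{E:four} holds in the amalgamated free product $L_1*_DM$, which is generated by $u$ and $v$.  By Lemma \ref{L:four} this product is a quotient of $\Pi$.  Its factors are finite, with $[L_1:D]\geq2$ and $[M:D]\geq3$, so it has a nonabelian free subgroup of finite index.
\end{proof}

\subsection{The End}

\begin{proof}[Proof of Theorem \ref{T:encode}]
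Construct $Q$ and $\zeta$ by Theorem \ref{T:ternary} and $\Pi$ by \eqref{E:pi}.  Every step is effective.  By Theorem \ref{T:ternary}(a), the word $w$ survives in each nontrivial quotient of $Q$, so Proposition \ref{P:collapse} gives (a).  Theorem \ref{T:ternary}(b) and Proposition \ref{P:model} give (b).
\end{proof}

We now need two published theorems.
\begin{enumerate}
\item[(S)] There is a finitely presented group for which the set of words that survive in some finite quotient is not recursive.  (Slobodskoi (1981); in this form, Bridson and Wilton (2015), Theorem 2.1.)
\item[(K)] For every recursive function $f$ there is a finitely presented, residually finite group whose word problem cannot be solved in time $O(f(j))$ on words of length $j$.  (Kharlampovich, Myasnikov, and Sapir (2017).)
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{T:insep}]
For the second assertion, apply Theorem \ref{T:encode} to the group in (S).

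For the first, suppose there were a separating algorithm, and compose it with the construction of Theorem \ref{T:encode}.  The composite halts on every pair $(J,w)$.  It accepts when $w=1$ in $J$, and it rejects when $w$ survives in a finite quotient of $J$.  So it solves the word problem in every finitely presented, residually finite group.  Let $f(j)$ be $j^2$ plus its longest running time on inputs of length at most $j^2$.  Then $f$ is recursive, and each such group has word problem solvable in time $O(f(j))$.  This contradicts (K).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:circle}]
Given a two-generator, two-relator presentation of a perfect group $\Pi$, construct $B$ by Proposition \ref{P:realize}.  If $\Pi$ is trivial, then $B$ implies balance for $\cG$, by Lemma \ref{L:hom}.  If $\Pi$ is large, it has a nontrivial finite quotient, which embeds in a member of $\cG$; so $B$ does not imply balance for $\cG$.  A decision procedure would therefore contradict Theorem \ref{T:insep}.
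\end{proof}

When $\cG$ is the class of finite groups, (S) alone is enough for this argument.  Since any one finite group can be checked by trial, it also follows that no recursive function of $m$ bounds the order of the smallest finite gain group, when there is one, for which a basis of $C_3(m,m,3)$ fails.

\begin{cor}\label{C:list}
Each of the following is undecidable.
\begin{enumerate}
\item[(i)] Whether a group with two generators and two relators has a proper subgroup of finite index; has a nontrivial finite-dimensional representation over a given field; has a subgroup of finite index with infinite abelianization; is large.
\item[(ii)] Whether a group with three generators and two relators is large.
\item[(iii)] Whether a finite acyclic $2$-complex, or a triangulated integral homology $4$-sphere, has a connected finite cover of degree greater than $1$.
\end{enumerate}
\end{cor}

\begin{proof}
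Each property in (i) holds in large groups and fails in the trivial group, so Theorem \ref{T:insep} applies.  For (ii), add a free generator: $\Pi*\bbZ$ is large if $\Pi$ is large, and it is $\bbZ$ if $\Pi$ is trivial.

For (iii), the presentation complex of $\Pi$ has $H_1=0$ and Euler characteristic $1$, so it is acyclic.  The boundary of its regular neighborhood in $\mathbb R^5$ is a closed orientable $4$-manifold with fundamental group $\Pi$ and Euler characteristic $2$, and a triangulation of it can be computed; see Macmanus and Vankov (2026), proof of Corollary E.  As $\Pi$ is perfect, this manifold is a homology sphere.  Either space has a cover of the stated kind exactly when $\Pi$ has a proper subgroup of finite index.
\end{proof}


\section*{References}

\begin{list}{}{\leftmargin=2em \itemindent=-2em \itemsep=2pt}

\item B.\ Baumslag and S.\ J.\ Pride (1978), Groups with two more generators than relators.  \emph{J.\ London Math.\ Soc.}\ (2) 17, 425--426.

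\item M.\ R.\ Bridson and H.\ Wilton (2015), The triviality problem for profinite completions.  \emph{Invent.\ Math.}\ 202, 839--874.

\item C.\ M.\ Campbell and E.\ F.\ Robertson (1980), A deficiency zero presentation for $\SL(2,p)$.  \emph{Bull.\ London Math.\ Soc.}\ 12, 17--20.

\item T.\ Kavitha, C.\ Liebchen, K.\ Mehlhorn, D.\ Michail, R.\ Rizzi, T.\ Ueckerdt, and K.\ A.\ Zweig (2009), Cycle bases in graphs: characterization, algorithms, complexity, and applications.  \emph{Computer Science Review} 3, 199--243.

\item O.\ Kharlampovich, A.\ Myasnikov, and M.\ Sapir (2017), Algorithmically complex residually finite groups.  \emph{Bull.\ Math.\ Sci.}\ 7, 309--352.

\item J.\ P.\ Macmanus and V.\ Vankov (2026), Undecidability in two-relator presentations and four-manifolds.  arXiv:2612.23192.

\item B.\ H.\ Neumann and H.\ Neumann (1959), Embedding theorems for groups.  \emph{J.\ London Math.\ Soc.}\ 34, 465--479.

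\item Q.\ Ren (2026), Hexagon contribution, cited as [Ren26a] in Macmanus and Vankov (2026) and described in their Section 4.

\item K.\ Rybnikov and T.\ Zaslavsky (2005), Criteria for balance in abelian gain graphs, with applications to piecewise-linear geometry.  \emph{Discrete Comput.\ Geom.}\ 34, 251--268.

\item K.\ Rybnikov and T.\ Zaslavsky (2006), Cycle and circle tests of balance in gain graphs: forbidden minors and their groups.  \emph{J.\ Graph Theory} 51, 1--21.

\item A.\ M.\ Slobodskoi (1981), Unsolvability of the universal theory of finite groups.  \emph{Algebra and Logic} 20, 139--156.

\end{list}

\end{document}
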